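\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsubsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\on}{\operatorname}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bG}{\mathbb G}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbf V}
\newcommand{\ol}{\overline}

\begin{document}

\title{The Guralnick--Thompson theorem for covers of bounded gonality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guralnick and Thompson conjectured, and Frohardt and Magaard finished proving, that the large composition factors of the monodromy group of a cover of complex curves of bounded genus are cyclic or alternating. We show that it suffices to bound the gonality. The result holds in every characteristic $p$ and with arbitrary wild ramification, once groups of Lie type in characteristic $p$ are allowed as well.
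\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main theorem}

\subsubsection{}
Let $k$ be an algebraically closed field of characteristic $p\geq 0$. A \emph{cover} is a finite separable map $Y\to X$ of smooth, connected, projective curves over $k$. Its \emph{monodromy group} is the Galois group of the Galois closure of $k(Y)/k(X)$. The \emph{gonality} of $Y$ is the least degree of a nonconstant rational function on $Y$.

\subsubsection{}
A bound on the genus of $Y$ is known to restrict the monodromy group, through the Riemann--Hurwitz formula. Questions about algebraic points of bounded degree lead instead to a bound on the gonality; see \cite{EHK}, \cite{KN}. This is a much weaker hypothesis. A cover of $\bP^1$ of degree $n$ and gonality $d$ can have genus $(d-1)(n-1)$, and Riemann--Hurwitz then gives no obstruction.

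\subsubsection{}
We show that the restriction on composition factors nevertheless persists.

\begin{thm}\label{t:main}
For every $p\geq0$ and $d\geq 1$ there is a constant $N(p,d)$ with the following property. If $Y\to X$ is a cover and $Y$ has gonality at most $d$, then every composition factor of the monodromy group is cyclic, alternating, of Lie type in characteristic $p$, or of order at most $N(p,d)$.
\end{thm}

The constant does not depend on $X$ or on the ramification. Arbitrarily large groups of each of the first three kinds occur already for $d=1$. The proof uses the classification of finite simple groups, and we do not make $N(p,d)$ explicit.

\begin{cor}
Let $\Phi\in k[x_1,\dots,x_m,T]$ be separable in $T$ and of total degree at most $d$ in the $x_i$. Then the conclusion of Theorem \ref{t:main} holds for the Galois group of $\Phi$ over $k(x_1,\dots,x_m)$, whatever the values of $m$ and $\deg_T\Phi$.
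\end{cor}

Indeed, by Bertini's theorem, restriction to a geometric generic line preserves the group, so we may take $m=1$. The group is then a subdirect product of monodromy groups of covers on which $T$ has degree at most $d$.

\subsection{Relation to earlier work}

\subsubsection{}
For $p=0$ and bounded genus, the statement is the conjecture of Guralnick--Thompson \cite{GT}, whose proof was completed by Frohardt--Magaard \cite{FM}. Neftin--Zieve \cite{NZ} have since determined the primitive groups that occur in large degree.

For $p>0$ and bounded genus, it is \cite{Gu} Conjecture 1.6. Guralnick proved it there for groups of Lie type of bounded dimension; see also \cite{Bu} Conjecture 4.12. As a curve of genus $g$ has gonality at most $g+1$, both statements are special cases of Theorem \ref{t:main}.

\subsubsection{}
For gonality, Ellenberg--Hall--Kowalski \cite{EHK} used expansion and the Li--Yau inequality to treat covers of a fixed complex curve attached to linear groups of bounded dimension. In positive characteristic, Poonen \cite{Po} treated modular curves. Cadoret--Tamagawa \cite{CT} obtained partial results on the conjectured growth of gonality for covers attached to mod $\ell$ cohomology.

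Theorem \ref{t:main} is uniform in the base curve and in the Lie rank. We have not found it in the literature even for $p=0$.

\subsubsection{}
Several of our tools have precedents. Castelnuovo's inequality is applied to monodromy groups in \cite{NZ}, and Scott's inequality \cite{Sc} in \cite{FM}. Theorem \ref{t:hurwitz}(1) is close to Guralnick's bounds in \cite{Gu}. Playing upper and lower bounds for Hilbert functions against each other is a device of Amoroso--Viada \cite{AV}. Our slicing is a form of Abhyankar's method of throwing away roots \cite{Ab}.

\subsection{Outline of the argument}

\subsubsection{}
Let $G$ be the monodromy group, $n$ the degree, and $f$ a function of degree at most $d$ on $Y$. The $n$ conjugates of $f$ have very few poles, so they satisfy many polynomial relations. We study the variety cut out by the relations of degree slightly less than $n$.

\subsubsection{}
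If this variety has bounded dimension, then $G$ acts on it birationally. Fixing a few coordinates gives a curve whose genus is much smaller than its number of automorphisms. For groups of Lie type in characteristic $\ell\neq p$, a Hurwitz-type bound forces this curve to have genus at most $1$. In unbounded rank this is impossible. In bounded rank, we use it to build a curve of genus at most $1$ on which the simple group itself acts.

\subsubsection{}
Otherwise the rank is unbounded, and some of the conjugates are indexed by $\bF_\ell^3$ in such a way that coplanar quadruples satisfy relations of very small degree. We deform them to elements whose algebraic dependences are exactly those of $\bF_\ell^3$. Such elements exist only in characteristic $\ell$.

\section{Preliminary material}

We call a finite simple group \emph{foreign} if it is of Lie type in a characteristic $\ell\neq p$. A finite group acting faithfully on a curve of genus at most $1$ has no nonabelian composition factors other than $A_5$ and $\on{PSL}_2(p^a)$. In particular, it has no large foreign one.

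\subsection{Conjugate functions}

\subsubsection{}\label{sss:setup}
Suppose Theorem \ref{t:main} fails for $(p,d)$. By the classification, there is a sequence of covers of gonality at most $d$ whose monodromy groups $G$ have foreign composition factors $S$ with $|S|\to\infty$. We suppress the index and pass to subsequences freely. The symbols $O(1)$, $o(1)$ and the word ``bounded'' refer to this sequence, and $c$ denotes a positive constant.

If a cover is factored as a tower, each composition factor of its monodromy group occurs for one of the steps. A curve dominated by $Y$ also has gonality at most $d$ (\cite{Po} Proposition A.1). So we may assume that $G$ acts primitively on the geometric generic fiber $\Omega$. Its size $n$ tends to infinity. We write $G_{v_1,\dots,v_j}$ for pointwise stabilizers.

Choose a nonconstant $f\in k(Y)$ of degree at most $d$. As $n>d$, it does not lie in $k(X)$, so its conjugates $f_v$ for $v\in\Omega$ are distinct. Let $C$ be the curve with function field $L=k(f_v:v\in\Omega)$. The group $G$ acts faithfully on $C$. All the $f_v$ have the same degree $\Delta$ on $C$, and:
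\begin{equation}\label{eq:delta}
[L^{G_v}:k(f_v)]\leq d,\qquad \Delta\leq d|G|/n.
\end{equation}
Each extension $L/k(f_v)$ is separable, since otherwise every $f_v$ would be a $p$th power in $L$.

\subsubsection{}
We record three elementary facts.

\begin{lem}\label{l:grid}
If for each $i$ the orbit of $v_i$ under $G_{v_1,\dots,v_{i-1}}$ has more than $e$ elements, then $f_{v_1},\dots,f_{v_j}$ satisfy no nonzero polynomial relation over $k$ of degree at most $e$.
\end{lem}

\begin{proof}
Each $f_{v_i}$ has more than $e$ conjugates over the field generated by the previous ones.
\end{proof}

\begin{lem}\label{l:castelnuovo}
If $G_v$ has an orbit of length $s$ on $\Omega\setminus\{v\}$, then $2g(C)-2\leq 2ds\Delta\log_2\Delta$.
\end{lem}

\begin{proof}
Let $w$ lie in the orbit. On the curve with function field $k(f_v,f_w)$, both generators have the same degree $D\leq ds$. Its genus is at most $(D-1)^2$, so its different over either $k(f_v)$ or $k(f_w)$ has degree at most $2D^2$. The pullback of this divisor to $C$ has degree at most $2D\Delta$.

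By primitivity, the graph with edges $g\{v,w\}$ is connected. So we can pass from $k(f_v)$ to $L$ by repeatedly adjoining a new $f_{w'}$, where $w'$ is adjacent to a vertex whose function is already present. There are at most $\log_2\Delta$ steps. The different of a compositum $F_1F_2/F_1$ is bounded by the pullback of that of $F_2/F_0$, for $F_0\subseteq F_1\cap F_2$. Hence each step contributes at most $2D\Delta$ to the different of $L/k(f_v)$.
\end{proof}

\begin{lem}\label{l:packing}
In a set of size at most $n$, a family of subsets of size at least $a=n^{1-o(1)}$, with pairwise intersections of size $n^{o(1)}$, has $n^{o(1)}$ members.
\end{lem}

\begin{proof}
By inclusion-exclusion, the union of $\lceil 2n/a\rceil$ members would have more than $n$ elements.
\end{proof}

\subsection{Intermediate results}

The results of this subsection are proved in \S\ref{s:hurwitz} and \S\ref{s:slice}.

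\subsubsection{Hurwitz bounds}

\begin{thm}\label{t:hurwitz}
Let a finite group $\Gamma$ act faithfully on a curve of genus $g$ over an algebraically closed field of characteristic $p$.
\begin{enumerate}
\item Suppose $\Gamma$ is a quotient of a finite subgroup of $\on{GL}_r(\ol{\bF}_\ell)$ by a central subgroup, where $\ell\neq p$. If $g\geq2$, then $2g-2\geq c(p,r)|\Gamma|$.
\item There is $A=A(p)$ such that, if $\Gamma$ has a foreign composition factor of order greater than $A$, then $2g-2\geq|\Gamma|/(\log|\Gamma|)^A$.
\end{enumerate}
\end{thm}

Combining (2) with Lemma \ref{l:castelnuovo} and \eqref{eq:delta}, we find that every orbit of $G_v$ on $\Omega\setminus\{v\}$ has length:
\begin{equation}\label{eq:subdegree}
s\geq n/(\log|G|)^{O(1)}.
\end{equation}

\subsubsection{Relations of low degree}
Let $\tau\subseteq\Omega$ be nonempty of size $n^{o(1)}$. Let $C_\tau\subseteq\bA^\tau$ be the curve with generic point $f_\tau=(f_u)_{u\in\tau}$, and let $D_\tau$ be the common degree of the coordinate functions on it. Let $W_\tau(e)$ be the zero set of the polynomials of degree at most $e$ that vanish on $C_\tau$. Let $\rho_\tau(e)$ be the largest dimension of a component of $W_\tau(e)$ containing $C_\tau$.

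We call $\tau$ \emph{thin} if $\rho_\tau(n^\alpha)$ is bounded for some fixed $\alpha<1$.

\begin{prop}\label{p:envelope}
If $D_\tau\leq n^{O(1)}$, then $\tau$ is thin. If $\tau$ is thin, there are a fixed $\alpha<1$ and an irreducible variety $Z_\tau\supseteq C_\tau$ of fixed dimension $\rho$ such that:
\begin{enumerate}[(a)]
\item $Z_\tau$ is a component of $W_\tau(n^\alpha)$, and lies in $W_\tau(n^\beta)$ for every fixed $\beta<1$.
\item $\deg Z_\tau\leq D_\tau n^{1-\rho+o(1)}$.
\item For fixed $\beta>\alpha$, every irreducible $Z'$ with $C_\tau\subseteq Z'\subseteq W_\tau(n^\beta)$ either has dimension less than $\rho$ or equals $Z_\tau$.
\end{enumerate}
\end{prop}

\subsubsection{Bases}\label{sss:basis}
Suppose $\log|G|=n^{o(1)}$. A \emph{basis} is a subset $\tau\subseteq\Omega$ that is maximal among those for which the squarefree monomials in $f_\tau$ are linearly independent over $k$.

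Put $m=|\tau|$. These monomials are sections of a line bundle of degree $m\Delta$ on $C$. So $2^m\leq m\Delta+1$, and $m=n^{o(1)}$. By maximality, for every $u\in\Omega$ we can write:
\[
f_u=A_u(f_\tau)/B_u(f_\tau),\qquad \deg A_u,\ \deg B_u\leq m,\qquad B_u(f_\tau)\neq0.
\]
For $u\in\tau$ we take $A_u$ to be the coordinate and $B_u=1$. In particular, $D_\tau=\Delta$.

Let $Z$ be irreducible with $C_\tau\subseteq Z\subseteq W_\tau(e)$, and put $T_u=A_u/B_u\in k(Z)$. This function is regular at the generic point of $C_\tau$, where it restricts to $f_u$. Clearing denominators gives the following \emph{transfer principle}: a relation of degree $\nu$ among $j$ of the $f_u$ also holds among the corresponding $T_u$, provided that $jm\nu\leq e$.

\subsubsection{Slices}

\begin{thm}\label{t:slice}
Suppose $\log|G|=n^{o(1)}$ and some basis is thin. Then there are a field $K/k$ with an action of $G$, distinct elements $T_u\in K$ with $gT_u=T_{gu}$, and points $v_1,\dots,v_j,w\in\Omega$ with $j$ bounded, such that the following holds.

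Let $\kappa$ be the algebraic closure of $k(T_{v_1},\dots,T_{v_j})$ in $K$. Let $M=G_{v_1,\dots,v_j}$, and let $M_0\trianglelefteq M$ be the subgroup acting trivially on $\kappa$. Then $K\ol\kappa$ is the function field of a smooth projective curve $E/\ol\kappa$, on which $M_0$ acts faithfully, and:
\[
1\leq\deg_E T_w\leq|M_0|\,n^{-1+o(1)},\qquad g(E)\leq|M_0|\,n^{-c}.
\]
\end{thm}

\subsection{Quoted results}

\subsubsection{Simple groups}\label{sss:groups}
Let $S$ be a large simple group of Lie type in characteristic $\ell$. We use the O'Nan--Scott theorem, the solvability of outer automorphism groups, and the following facts. See \cite{KL} Chapter 5 for (G1) and (G2).

\begin{enumerate}[(G1)]
\item $|\on{Out}S|=O(\log|S|)$, a Sylow $\ell$-subgroup has order at least $|S|^{1/3}$, and the universal cover of $S$ is its simply connected form. The least index of a proper subgroup exceeds every fixed power of $\log|S|$. For a classical group with natural module $\bF_q^r$, it is at least $q^{cr}$.
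\item (Landazuri--Seitz.) A nontrivial projective representation of $S$ of dimension $b$, in characteristic other than $\ell$, satisfies $|S|\leq b^{O(\log b)}$. In bounded rank, $b\geq|S|^c$.
\item (\cite{LS}.) A primitive action of degree $n$ of an almost simple classical group $G$ either has $|G|\leq n^{O(1)}$ or is a subspace action. The latter are actions on an orbit of subspaces of the natural module, on pairs of subspaces of complementary dimensions (linear groups), or on quadratic forms (symplectic groups with $\ell=2$).
\item (\cite{Lu}, \cite{KL} Proposition 5.4.6, and Steinberg's tensor product theorem.) Let $N$ be quasisimple and classical, with natural module $\bF_q^r$ and $r$ large. Let $V$ be a nontrivial absolutely irreducible module of dimension $b$ over a field $\bF_Q$ of characteristic $\ell$. Then $Q\geq q^{\log r/(2\log b)}$. Each Sylow $\ell$-subgroup fixes a unique line of $V$. If $b<r^3/10$, then there are at most $q^{O(r)}$ such lines. If $b<r^2/3$, then $V$ is the natural module, up to automorphisms of $N$ and extension of scalars.
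\end{enumerate}

\subsubsection{Algebraic matroids}

\begin{thm}[\cite{Go}, \cite{EH}]\label{t:matroid}
Let $F'/F$ be a field extension of transcendence degree $3$. Suppose elements of $F'$ are indexed by $\bP^2(\bF_\ell)$, with $\ell$ prime, so that any two are algebraically independent over $F$, and three are dependent exactly when they are collinear. Then $F$ has characteristic $\ell$.
\end{thm}

\section{Proof of Theorem \ref{t:hurwitz}}\label{s:hurwitz}

\subsection{Setup}
Put $\chi=(2g-2)/|\Gamma|$ and let $g_0$ be the genus of the quotient curve. For each branch point choose an inertia group $I$, with lower ramification groups $I_i$. It has the form $P\rtimes\Theta$, with $P$ a $p$-group (trivial if $p=0$) and $\Theta$ cyclic of order prime to $p$. We have:
\begin{equation}\label{eq:rh}
\chi=2g_0-2+\sum_I\delta(I),\qquad \delta(I)=\sum_{i\geq0}\frac{1-1/|I_i|}{[I:I_i]}.
\end{equation}

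\subsection{Bounded dimension}

\subsubsection{}\label{sss:jordan}
In the situation of (1), the preimage of $I$ in $\on{GL}_r$ has a normal Sylow $p$-subgroup $\widetilde P$ with abelian complement. As $\ell\neq p$, the group $\widetilde P$ is monomial, so it has an abelian subgroup of index at most $r!$. By the Chermak--Delgado theorem it has a characteristic abelian subgroup $P_0$ of index at most $(r!)^2$. The complement permutes the at most $r$ eigencharacters of $P_0$, so a subgroup of index at most $r!$ centralizes $P_0$.

Thus $I$ has an abelian subgroup $B$ of index at most $J=(r!)^3$. Monomiality also shows that the elementary abelian $p$-subgroups of $\Gamma$ have rank bounded in terms of $r$.

\subsubsection{}
By transitivity of the different, $[I:B]\,\delta(I)-\delta(B)$ is a nonnegative integer. By Hasse--Arf, $\delta(B)=\sum_{i\geq0}(1-1/|B^i|)$ in the upper numbering. Hence:
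\[
J!\,\chi=a+\sum_i(1-1/m_i)
\]
with integers $a\geq-2J!$ and $m_i\geq2$. If $J!\chi<1$, the number of terms is bounded. Sums of a bounded number of terms $1-1/m$ contain no infinite strictly decreasing sequence. So the positive values of $\chi$ are bounded below, proving (1).

\subsection{Large dimension}

\subsubsection{}
Suppose next that $\Gamma$ is a foreign simple classical group, so $\Gamma\subseteq\on{PGL}_r(\ol\bF_\ell)$, with $r$ large in terms of $p$. Then $\chi>0$. We claim that $\chi\geq(2r^8)^{-4}$.

Let $U$ be the module of $r\times r$ matrices under conjugation, and put $W=U^{\otimes4}$. We need three estimates.

\subsubsection{}
First, the invariants and coinvariants of $\Gamma$ on $W$ have dimension at most an absolute constant $c_0$. Indeed, $\Gamma$ contains an alternating group of degree $\lfloor r/2\rfloor-1$ that permutes a basis with at most five orbits. For this subgroup, $W$ is a permutation module with boundedly many orbits.

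Second, $\dim W^{I_i}\geq r^8/|I_i|$ for all $i\geq 0$. For a group of order prime to $\ell$, this holds because the Brauer character of $U$ is nonnegative. In general, $I_i$ has a normal $\ell$-complement with cyclic quotient, and a cyclic $\ell$-group has Jordan blocks of size at most its order.

Third, $\dim W^I\geq 2c_0+1$. The $\Theta$-module $B=(U\otimes U)^P$ is self-dual, and $\Theta$ is cyclic, so:
\[
\dim W^I\geq\dim\on{End}_\Theta(B)\geq\dim B.
\]
The group $P$ lifts to a finite $p$-subgroup of $\on{GL}_r$, which is monomial. So $U$ contains a permutation module for $P$ of degree $r$, namely the diagonal matrices. Therefore $\dim B$ is at least the number of orbits of $P$ on pairs of basis lines. Now $P$ has either at least $\sqrt r$ orbits on the lines, or an orbit of size $p^j\geq\sqrt r$. Such an orbit has a chain of $j$ block systems, and so gives at least $j$ orbits on pairs. Hence $\dim B$ tends to infinity with $r$.

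\subsubsection{}
The Grothendieck--Ogg--Shafarevich formula \cite{Ra} gives the following form of Scott's inequality:
\[
(2g_0-2)r^8+\sum_I\sum_{i\geq0}\frac{r^8-\dim W^{I_i}}{[I:I_i]}\geq-2c_0.
\]
Subtracting this from $r^8$ times \eqref{eq:rh}, we get for every inertia group $I$:
\[
r^8\chi\geq\dim W^I-r^8/|I|-2c_0\geq1-r^8/|I|.
\]
So either $\chi\geq1/(2r^8)$, or all inertia groups have order at most $2r^8$. In the latter case, either $\chi\geq1/2$ or there are at most four branch points. As $\chi\prod_I|I|$ is a positive integer, the claim follows.

\subsection{Conclusion}
Let $S$ be a large foreign composition factor of $\Gamma$. It occurs in a chief factor $S^t$, where $t\leq\log_2|\Gamma|$. The stabilizer of one copy of $S$ maps to $\on{Aut}S$. Let $\Gamma_0$ be the preimage of $S$, and $\Gamma_1$ the kernel. Then $[\Gamma:\Gamma_0]\leq t|\on{Out}S|$.

The group $S$ acts faithfully on the quotient curve by $\Gamma_1$, so this curve has genus $g_1\geq2$. The two cases above give $2g_1-2\geq|S|/(\log|S|)^{O(1)}$. Since $2g-2\geq|\Gamma_1|(2g_1-2)$, we obtain (2).

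\section{Proof of Theorem \ref{t:slice}}\label{s:slice}

\subsection{Hilbert functions}

\subsubsection{}
For a reduced $Z\subseteq\bA^m$, let $h_Z(\nu)$ be the dimension of the space of functions on $Z$ given by polynomials of degree at most $\nu$. The following bounds are due to Chardin \cite{Ch} and Chardin--Philippon \cite{CP}. We recall a proof valid in any characteristic.

\begin{lem}\label{l:hilbert}
Let $Z$ be a union of $\rho$-dimensional components of a closed subset of $\bA^m$ defined in degree at most $e$. Put $\delta=\deg Z$. For $\nu\geq me$:
\[
\delta\binom{\nu-me+\rho}{\rho}\leq h_Z(\nu)\leq\delta\binom{\nu+\rho}{\rho}.
\]
If $Z$ is an irreducible curve, its geometric genus is at most $me\delta$.
\end{lem}

\begin{proof}
Choose a general affine-linear map $\pi:\bA^m\to\bA^\rho$. Its fiber over $0$ meets $Z$ transversally in $\delta$ points $z_i$, which lie on no other component. A polynomial of degree $\nu$ vanishing to order $\nu+1$ along $Z$ at every $z_i$ vanishes, by B\'ezout, on the preimage in $Z$ of each line through $0$. This gives the upper bound.

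Fix $z=z_i$. Take $m$ general linear combinations $F_a$ of the defining equations and the coordinates of $\pi$, so that $R=\mathcal O_{\bA^m,z}/(F_1,\dots,F_m)$ is Artinian. Write $F_a(x)-F_a(y)=\sum_bF_{ab}(x,y)(x_b-y_b)$, and put $B=\det(F_{ab})$. As a function of $y$, the element $B(z,y)$ generates the socle of $R$ (\cite{BH} \S2.3). By Cramer's rule, $B(z',y)=0$ in $R$ for every other common zero $z'$. Applying a linear functional on $R$ to $B(x,y)$, we get a polynomial $s_i(x)$ of degree at most $me$ with $s_i(z_j)=\delta_{ij}$.

The $s_i$ are linearly independent over $k[\pi]$ on $Z$: expand a relation at the point $z_i$ whose coefficient has least order at $0$. This gives the lower bound. For a curve, compare it with the bound $h_Z(\nu)\leq\nu\delta+1-g$, valid for large $\nu$.
\end{proof}

\subsubsection{Proof of Proposition \ref{p:envelope}}
Put $m=|\tau|$. If $C_\tau\subseteq Z\subseteq W_\tau(\nu)$, then counting poles gives:
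\begin{equation}\label{eq:hilbert}
h_Z(\nu)=h_{C_\tau}(\nu)\leq\nu mD_\tau+1.
\end{equation}
Since $h_Z(\nu)\geq\binom{\nu+\dim Z}{\dim Z}$, taking $\nu=\lfloor\sqrt n\rfloor$ proves the first assertion.

Now let $\tau$ be thin. The function $\rho_\tau$ is nonincreasing and integer valued. By a diagonal argument, there are $0<\alpha<1$ and $\rho$ such that $\rho_\tau(n^\beta)=\rho$ eventually, for each fixed $\beta\in[\alpha,1)$. Hence $\rho_\tau(e^+)=\rho$ for some integers $e^+=n^{1-o(1)}$. Let $Z_\tau$ be a $\rho$-dimensional component of $W_\tau(e^+)$ containing $C_\tau$. Then (a) holds. Lemma \ref{l:hilbert} and \eqref{eq:hilbert} with $\nu=e^+$ give (b).

For (c) we may take $\beta<1$. Suppose $Z'\neq Z_\tau$ has dimension $\rho$. Both are components of $W_\tau(n^\alpha)$. For $\nu=\lfloor n^\beta\rfloor$, they and their union have the same value of $h(\nu)$, by \eqref{eq:hilbert}. The two binomial coefficients in Lemma \ref{l:hilbert} have ratio $1+o(1)$. So the sum of the two degrees is at most $1+o(1)$ times the smaller one, which is absurd. \qed

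\subsection{The action of $G$}
Let $\tau$ be a thin basis, $Z=Z_\tau$ and $K=k(Z)$. Define $T_u\in K$ as in \S\ref{sss:basis}. For $g\in G$ and $u\in\Omega$, the transfer principle gives:
\begin{equation}\label{eq:action}
T_{gu}=A_u(T_{g\tau})/B_u(T_{g\tau}).
\end{equation}
So the tuple $T_{g\tau}$ generates $K$, and is the generic point of a $\rho$-dimensional variety $Z'\subseteq\bA^\tau$. This variety contains $C_\tau$, because $T_{g\tau}$ specializes to $f_{g\tau}$. By transfer, it lies in $W_\tau(n^\beta)$ for each fixed $\beta<1$. Thus $Z'=Z$, by Proposition \ref{p:envelope}(c).

It follows that $T_\tau\mapsto T_{g\tau}$ defines an automorphism of $K$. By \eqref{eq:action}, it sends $T_u$ to $T_{gu}$ for every $u$.

\subsection{Slicing}
Choose $v_1,\dots,v_{\rho-1},w\in\tau$ whose coordinates form a transcendence basis of $K$. Define $\kappa$, $M$ and $M_0$ as in the theorem, with $j=\rho-1$. As $\kappa$ is algebraically closed in $K$, the action of $M_0$ extends to $K\ol\kappa$ over $\ol\kappa$.

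Intersect $Z$, over $\ol\kappa$, with the linear space $x_{v_i}=T_{v_i}$, $1\leq i\leq j$. This geometric generic fiber is a union of conjugate curves, one of which is birational to $E$. Their number is the separable degree of $\kappa$ over $k(T_{v_1},\dots,T_{v_j})$, which is at least $[M:M_0]$. Now $\deg Z\leq|G|n^{-\rho+o(1)}$ by \eqref{eq:delta} and Proposition \ref{p:envelope}(b), while $|M|\geq|G|n^{1-\rho}$. So each of these curves has degree at most:
\[
\deg Z/[M:M_0]\leq|M_0|\,n^{-1+o(1)}.
\]
This bounds the degree of the nonconstant coordinate $T_w$.

Each curve is also a component of the intersection of $W_\tau(n^\alpha)$ with the linear space, because its generic point lies over that of $Z$. Lemma \ref{l:hilbert} gives $g(E)\leq|M_0|n^{\alpha-1+o(1)}$. This proves Theorem \ref{t:slice}.

\section{Proof of Theorem \ref{t:main}}

We return to the sequence of \S\ref{sss:setup}. Step 1 determines the shape of $G$. Steps 2 and 3 reach a contradiction when the Lie rank of $S$ is bounded and unbounded, respectively.

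\subsection{Step 1}

\subsubsection{Nonabelian socle}
Suppose the socle of $G$ is $S_1\times\dots\times S_t$, a product of isomorphic nonabelian simple groups. The orbits $S_iv$ have a common size $a\geq5$. By O'Nan--Scott, either $n=a^t$, or $a=|S_1|$ and $n\geq a^{t/2}$.

The group $G_v$ preserves $\bigcup_iS_iv$, which has at most $ta$ elements. Also $\log|G|\leq(ta)^{O(1)}$. So \eqref{eq:subdegree} gives $a^{t/2}\leq(ta)^{O(1)}$, and $t$ is bounded. The only large nonabelian composition factor of $G$ is then $S_1$, so $S_1\simeq S$. Now (G1) gives $\log|G|=a^{o(1)}$, and hence $n\leq a^{1+o(1)}$.

For any $g\notin G_v$, the centralizer of $g$ in $G_v$ fixes $gv$. Therefore \eqref{eq:subdegree} also gives:
\begin{equation}\label{eq:class}
|g^G|\geq n^{1-o(1)}.
\end{equation}
If $t\geq2$, we must have $a=|S|$. Take $g\neq1$ central in a Sylow $\ell$-subgroup of $S_1$. Then $|g^G|\leq|S|^{2/3+o(1)}$, contradicting \eqref{eq:class}. So $G$ is almost simple with socle $S$. In this case we put $G^+=S$.

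\subsubsection{Abelian socle}\label{sss:affine}
Otherwise $\Omega=V$ is a vector space over a prime field, and $G=V\rtimes H$ with $H$ irreducible. Here $\log|G|=O((\log n)^2)$. So every nonzero orbit of $H$ on $V$ has size $n^{1-o(1)}$.

Thus $H$ permutes no nontrivial direct sum decomposition of $V$, since the union of the summands would be too small. It preserves no nontrivial tensor decomposition either, since there would be $O(n^{3/4})$ pure tensors.

Let $\bF_Q$ be maximal among subfields of $\on{End}V$ normalized by $H$. Put $b=\dim_{\bF_Q}V$, and let $H_0$ be the subgroup of $\bF_Q$-linear elements. Then $S$ is a composition factor of $H_0$, so $b\geq2$.

Let $N\subseteq H_0$ be normal in $H$. By Clifford theory, the algebra $\bF_Q[N]\subseteq\on{End}V$ is simple. Its center is $\bF_Q$ by maximality, so it defines an $H$-stable tensor decomposition. Hence $N$ is either scalar or absolutely irreducible.

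Take $N$ minimal among the nonscalar such subgroups, so that $N/Z(N)$ is a chief factor. By Schur's lemma, $H_0$ modulo scalars embeds in $\on{Aut}N$, and it acts trivially on $Z(N)$. There are two possibilities.
\begin{itemize}
\item $N/Z(N)$ is elementary abelian, of order $b^2$. Then $H_0$ modulo scalars has order $b^{O(\log b)}$.
\item $N$ is a central product of quasisimple groups. There is only one, as there is no stable tensor decomposition, so $N/Z(N)\simeq S$. If $S$ and $V$ have different characteristics, (G2) gives the same bound $b^{O(\log b)}$.
\end{itemize}
This bound would force $b\to\infty$ and $|H|\leq Q\,b^{O(\log b)}\log_2Q=n^{o(1)}$, which is impossible.

So $N$ is a quasisimple cover of $S$, and $V$ has the characteristic $\ell\neq p$ of $S$. The subgroup $H\cap\bF_Q^\times N$ has index $n^{o(1)}$ in $H$. In this case we put $G^+=V\rtimes N$.

In both cases, $G^+$ is transitive on $\Omega$ and $\log|G|=n^{o(1)}$.

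\subsection{Step 2}

Suppose the rank of $S$ is bounded.

\subsubsection{}\label{sss:quasirandom}
We have $|G|\leq n^{O(1)}$ by (G2). We also have $n\leq|S|^{O(1)}$; in the affine case this follows from $|H|\geq n^{1-o(1)}$ and $Q\leq\sqrt n$.

Consequently, every nontrivial irreducible complex representation of $G^+$ has dimension at least $n^c$. For $S$ and $N$ this is (G2). A representation that is nontrivial on $V$ contains a nontrivial $N$-orbit of characters of $V$, and such an orbit has size at least $|S|^c$. In particular, proper subgroups of $G^+$ have index at least $n^c$.

\subsubsection{}
A basis is thin by Proposition \ref{p:envelope}, so Theorem \ref{t:slice} applies. We have $j\geq1$, as otherwise $M_0=G$ would violate Theorem \ref{t:hurwitz}(2). In the affine case we may take $v_1=0$.

Let $M_1$ be $M_0\cap S$ or $M_0\cap\bF_Q^\times N$, according to the case. It has index $n^{o(1)}$ in $M_0$. By (G1), it satisfies the hypothesis of Theorem \ref{t:hurwitz}(1) with $r$ bounded. Hence $g(E)\leq1$.

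It follows that a subgroup $\Gamma\subseteq M_1$ of bounded index acts on $E$ by translations, either of an elliptic curve or of $\bG_m\subseteq\bP^1$. In genus $0$, this uses Dickson's list of finite subgroups of $\on{PGL}_2$ and the bound on $p$-ranks in \S\ref{sss:jordan}.

We have $|\Gamma|\geq n^{1-o(1)}\deg_ET_w$. So $\Gamma\cap G^+$ is a subgroup of $S$ or of $N$ of order at least $n^{1/2-o(1)}$. It is therefore noncentral, and it normally generates $G^+$.

\subsubsection{}
Put $O=\Gamma w\subseteq\Omega$. The function $T_w$ descends to a function $R$ on $E/\Gamma_w$. Let $D$ be its degree. Then $|O|/D=|\Gamma|/\deg_ET_w$, so:
\[
|O|=n^{1-o(1)},\qquad D=n^{o(1)}.
\]
Regard $E/\Gamma_w$ as (the completion of) a group $\bG$ over $\ol\kappa$, written additively. Identify $O$ with the finite subgroup $\Gamma/\Gamma_w\subseteq\bG(\ol\kappa)$, writing $u\mapsto a_u$. The tautological point $x\in\bG(\ol K)$ then satisfies:
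\begin{equation}\label{eq:param}
T_u=R(x+a_u),\qquad u\in O.
\end{equation}
We extend each $g\in G$ to $\ol K$, and denote conjugation by a superscript.

\begin{lem}\label{l:constant}
For every $g\in G^+$, there is an isomorphism $\bG^g\simeq\bG$ over $\ol K$ taking $a_u^g$ to $a_u$ for all $u\in O$.
\end{lem}

\begin{proof}
For $\bG_m$ this is clear, because the $a_u$ are roots of unity. Let $\bG$ be elliptic, with $j$-invariant $J$. Replace $K$ and $\kappa$ by their perfect closures. The field of moduli $k_0$ of $(\bG,(a_u))$ is algebraic over $k(J)$. It lies in $\kappa$, since $E$ and the action of $\Gamma$ are defined there. It suffices to show that $G^+$ fixes $k_0$.

\smallskip
\emph{First, we claim that $J\in g\kappa$ whenever $|O\cap gO|\geq|O|^2/2n$.} Suppose not. Then $J$ is transcendental over $g\kappa$. Choose an embedding $\sigma$ of $\ol K$ into a larger algebraically closed field, fixing $g\ol\kappa$ pointwise, with $\sigma J$ transcendental over $\ol K$.

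By \eqref{eq:param}, the points $(T_u,\sigma T_u)$ with $u\in gO$ lie on the curve:
\[
y\mapsto\big(R^g(x^g+y),\,R^g(\sigma(x^g)+y)\big)\in\bP^1\times\bP^1,
\]
which has degree at most $D$ over each factor. Its preimage under $R\times R^\sigma$ in $\bG\times\bG^\sigma$ has degree at most $D^2$ over each factor, and each component dominates both factors. This preimage contains $(x+a_u,x^\sigma+a_u^\sigma)$ for $u\in O\cap gO$. So some component $\Sigma$ contains $n^{1-o(1)}$ points of a coset of the group $\Lambda=\{(a_u,a_u^\sigma)\}$, which has order at most $n$.

Distinct translates of $\Sigma$ meet in at most $\Sigma^2\leq2D^4$ points. By Lemma \ref{l:packing}, the stabilizer of $\Sigma$ in $\Lambda$ has order $n^{1-o(1)}$. This group acts freely on the surface, so its order divides $\Sigma^2$. Hence $\Sigma^2=0$ and $\Sigma$ is an elliptic curve. Thus $\bG$ and $\bG^\sigma$ are isogenous, contradicting the choice of $\sigma J$.

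\smallskip
\emph{Second, the condition on $g$ holds for a proportion $1-o(1)$ of $G^+$.} The mean of $|O\cap gO|$ is $|O|^2/n$. By Schur orthogonality and \S\ref{sss:quasirandom}, its variance is at most $|O|^2n^{-c}$ (as in \cite{Gow}). Now apply Chebyshev's inequality.

\smallskip
Thus $\kappa$ contains $gJ$ for a proportion $1-o(1)$ of $g\in G^+$. Among relatively algebraically closed subfields $\kappa'\subseteq\kappa$ containing $k$ and having this property along some subsequence, choose one of least transcendence degree. For $h\in G^+$, the field $\kappa'\cap h\kappa'$ has the same property. So $\kappa'$ is stable under $G^+$. It therefore contains $J$, and hence $k_0$. Finally, $\Gamma\cap G^+$ fixes $\kappa'$ pointwise and normally generates $G^+$, so $G^+$ does too.
\end{proof}

\subsubsection{}
By \eqref{eq:param} and Lemma \ref{l:constant}, for each $g\in G^+$ there is a function $R_g$ of degree $D$ on $\bG_{\ol K}$ with $T_{gu}=R_g(a_u)$ for all $u\in O$. Let $\mathcal P\subseteq\bA^{G^+}_{\ol K}$ be the closure of the image of $(R_g)_g$. It is an irreducible curve of geometric genus at most $1$.

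For $u\in\Omega$, put $P_u=(T_{gu})_g$. The group $G^+$ acts by permuting coordinates, with $hP_u=P_{hu}$. The curve $\mathcal P$ contains $P_u$ for all $u\in O$.

Two distinct translates of $\mathcal P$ share only $n^{o(1)}$ of the points $P_u$. Indeed, on either curve, $1+\log_2D$ suitable coordinates generate the function field. After adding at most one more coordinate to the two sets so obtained, the projections of the two curves are distinct. They have degree $n^{o(1)}$, and any one coordinate separates the $P_u$. So B\'ezout's inequality applies.

By Lemma \ref{l:packing}, $\mathcal P$ has $n^{o(1)}$ translates. By \S\ref{sss:quasirandom}, it is therefore stable under $G^+$. It then contains every $P_u$, so the action is faithful. This contradicts the fact that $G^+$ has a large foreign composition factor.

\subsection{Step 3}

Suppose $S$ is classical, with natural module $\bV=\bF_q^r$ and $r\to\infty$.

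\subsubsection{The possible actions}
In the almost simple case, apply \eqref{eq:class} to a long root element. We get $n\leq q^{O(r)}$. By (G3), the action is a subspace action, and the subspaces involved have bounded dimension or codimension.

In the affine case, let $\lambda\leq q^{r^2}$ be the number of lines fixed by Sylow $\ell$-subgroups of $N$. Their union is $H$-stable, so $Q^{b/2}\leq\lambda$. By (G4):
\[
\frac{b\log r}{4\log b}\leq\log_q\lambda.
\]
This gives $b<r^3/10$, hence $\lambda\leq q^{O(r)}$, hence $b<r^2/3$. So $V$ is a scalar extension of $\bV$. If $Q\geq q^2$, the scalar multiples of vectors of $\bV$ would contain an $H$-orbit of size at most $Q^{r/2+1}$. Thus $V=\bV$.

Up to duality, $\Omega$ is therefore one of the following:
\begin{enumerate}
\item The set $\bV$, with $G^+=\bV\rtimes N$.
\item The orbit of a subspace $U$ of bounded dimension.
\item For linear $S$, the orbit of a pair $(U,U')$ with $\dim U=\on{codim}U'$ bounded.
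\item For symplectic $S$ and $\ell=2$, the orbit of a quadratic form $\mathsf q$ polarizing to the symplectic form.
\end{enumerate}

\subsubsection{}
We only use the following features of these actions.

\begin{lem}\label{l:geometry}
We have $q=n^{o(1)}$, and proper subgroups of $G^+$ have index at least $n^c$. The stabilizer of a bounded tuple in $\Omega$ has a subgroup of index $n^{o(1)}$, contained in $G^+$, that is an extension of a quasisimple classical group of dimension $r-O(1)$ over $\bF_q$ by an $\ell$-group.

Moreover, there is a subset $\Pi\subseteq\Omega$, identified with $\bF_\ell^3$, such that:
\begin{enumerate}[(i)]
\item Every affine automorphism of $\Pi$ is induced by $G$.
\item The pointwise stabilizer of a plane in $\Pi$ has index at most $n^{3+o(1)}$ in $G$.
\item For affinely independent $u_0,\dots,u_3\in\Pi$, each orbit $G_{u_0,\dots,u_{i-1}}u_i$ has size $n^{1-o(1)}$.
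\end{enumerate}
\end{lem}

\begin{proof}
We give $\bV$ the zero form in the linear case, and the form $\mathsf q$ in case (4). In cases (1) and (4), put $\bV_1=\bV$. Otherwise write $\bV=\bV_0\perp\bV_1$, with $\bV_0\supseteq U$ of bounded dimension, and with $\bV_1\subseteq U'$ in case (3). Write $U=U_0\oplus\langle z\rangle$.

To a singular vector $x\in\bV_1$ we attach the following point of $\Omega$, in the four cases respectively:
\[
x,\qquad U_x=U_0+\langle z+x\rangle,\qquad(U_x,U'),\qquad\mathsf q+(x,-)^2.
\]
This assignment is injective, and equivariant for the quasisimple classical group of $\bV_1$. Let $x_1,x_2,x_3$ be a basis of a totally singular subspace of $\bV_1$, and let $\Pi$ correspond to their $\bF_\ell$-span.

By Witt's theorem, the stabilizer of each point of $\Pi$ induces the full group $\on{GL}_3(\bF_\ell)$ fixing that point. Determinants and spinor norms can be corrected on a complement, as $r$ is large. These groups generate the affine group, which gives (i).

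Witt's theorem also shows that the orbits in (iii) have size at least $q^{r-O(1)}$. The orbit $G_{u_0}u_1$ has size at most $q^{r+O(1)}$. Indeed, this is clear in cases (1) and (4), and $U_x$ meets $U$ in a hyperplane. So \eqref{eq:subdegree} gives $n=q^{r(1+o(1))}$. This proves (iii) and $q=n^{o(1)}$. The bound on indices follows from (G1), together with the irreducibility of $\bV$ over $\bF_\ell$ in case (1).

Up to index $q^{O(1)}|\on{Out}S|=n^{o(1)}$, fixing a nonempty bounded tuple of points amounts to fixing boundedly many vectors and covectors in a classical group. In case (1) this group is the stabilizer of the first point, and in case (4) it is the orthogonal group of the first form. This gives the asserted structure of stabilizers. For three noncollinear points of $\Pi$, fixing these vectors and covectors fixes their whole plane, which gives (ii).
\end{proof}

\subsubsection{}

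\begin{lem}\label{l:not-thin}
No basis is thin.
\end{lem}

\begin{proof}
Otherwise, apply Theorem \ref{t:slice}. Let $M'\subseteq M$ be the subgroup of Lemma \ref{l:geometry}. Then $M_0\cap M'$ is normal in $M'$ and has index $n^{o(1)}$ in $M_0$. By Theorem \ref{t:hurwitz}(2), it does not surject onto the quasisimple quotient of $M'$, so its image there is central.

Thus $M_0$ has an $\ell$-subgroup $B\subseteq G^+$ of index $n^{o(1)}$. It has order at least $n^{1-o(1)}$, and $g(E)=o(|B|)$. As $\ell\neq p$, the classical Hurwitz bound gives $g(E)\leq1$. So $B$ has a subgroup of bounded index that is abelian on two generators. But $B$ has exponent at most $\ell(r+1)=n^{o(1)}$, a contradiction.
\end{proof}

\subsubsection{}

\begin{lem}\label{l:coplanar}
The functions attached to any four coplanar points of $\Pi$ satisfy a nonzero relation over $k$ of degree $n^{o(1)}$.
\end{lem}

\begin{proof}
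By (i), it suffices to treat one plane $\tau\subseteq\Pi$. It has size $n^{o(1)}$, and $D_\tau\leq n^{2+o(1)}$ by (ii) and \eqref{eq:delta}. Proposition \ref{p:envelope} gives a variety $Z_\tau$ of dimension $\rho$ and degree at most $n^{3-\rho+o(1)}$. So $\rho\leq3$. If $\rho=3$, projecting $Z_\tau$ to four coordinates gives the relation. Suppose that $\rho\leq2$.

\smallskip
Let $\tau'$ be a basis, and fix $\beta<1$ close to $1$. Let $Z$ be a component of $W_{\tau'}(n^\beta)$ containing $C_{\tau'}$, with its functions $T_u$. For any $g\in G$, transfer and Proposition \ref{p:envelope}(c) show that $T_{g\tau}$ is the generic point of either a curve or a surface equal to $Z_\tau$.

By (c) and (i), $Z_\tau$ is stable under a doubly transitive group of coordinate permutations. So if it is a surface, any two coordinates on it are independent. In either case, for distinct $v,w\in g\tau$, every $T_u$ with $u\in g\tau$ is algebraic over $k(T_v,T_w)$.

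\smallskip
Call a pair of distinct points in a translate of $\tau$ an \emph{edge}. The group $G$ is transitive on ordered edges. For an edge $(v,w)$, let $B(v,w)\subseteq\Omega$ be the smallest set that contains $v$ and $w$, and contains each translate of $\tau$ meeting it in two points. These sets all have the same size. So if $B(v,w)$ contains an edge $(v',w')$, it equals $B(v',w')$.

By (iii), $v$ has $n^{1-o(1)}$ neighbors in $B(v,w)$, and the same then holds for each of those neighbors. Hence $B(v,w)$ contains $n^{2-o(1)}$ edges. Distinct translates share no edge, so there are $n^{o(1)}$ translates. Therefore $B(v,w)$ is stable under $G^+$, and equals $\Omega$.

Every $T_u$ is thus algebraic over $k(T_v,T_w)$, so $\dim Z\leq2$. Then $\tau'$ is thin, contradicting Lemma \ref{l:not-thin}.
\end{proof}

\subsubsection{Deforming the configuration}
Fix affinely independent $u_0,\dots,u_3\in\Pi$. By (iii) and Lemma \ref{l:grid}, the functions $f_{u_0},\dots,f_{u_3}$ satisfy no relation of degree at most $\sqrt n$. The same holds for any noncollinear triple in $\Pi$.

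Let $F'$ be an algebraic closure of $k(t_0,\dots,t_3)$. Extend the homomorphism $t_i\mapsto f_{u_i}$ to a place $\pi:\mathcal O\to\ol L$, where $\mathcal O$ is a valuation ring of $F'$. We construct lifts $y_u\in\mathcal O$ of the $f_u$ for $u\in\Pi$, starting from $y_{u_i}=t_i$.

Suppose three noncollinear points $a,b,c$ have been lifted, and $u$ lies in their plane. Let $\Phi$ be the relation of Lemma \ref{l:coplanar}. The polynomial $\Phi(f_a,f_b,f_c,-)$ is nonzero, by the first paragraph. Since $F'$ is algebraically closed, its root $f_u$ lifts to a root $y_u\in\mathcal O$ of $\Phi(y_a,y_b,y_c,-)$.

In this way we first lift the plane through $u_0,u_1,u_2$. We then lift each remaining point using $u_0$, $u_3$ and one point of that plane. Every point is reached in at most two steps. So, by B\'ezout, any bounded tuple $y$ of lifts has the property that $(t,y)$ is the generic point of a four-dimensional variety $Z_y$ over $k$ of degree $n^{o(1)}$.

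\subsubsection{}
The lifts of four coplanar points satisfy their relation $\Phi$. Otherwise $Z_y\cap\{\Phi=0\}$ would have dimension $3$ and degree $n^{o(1)}$. It contains the specialization $\pi(t,y)$. Projecting to the $t$-coordinates would give a relation of degree $n^{o(1)}$ among $f_{u_0},\dots,f_{u_3}$.

The lifts of three noncollinear points are algebraically independent. Otherwise, projecting $Z_y$ would give a relation of degree $n^{o(1)}$ among them, and this would specialize to the $f_u$.

Hence the lifts of the points of a plane are algebraic over the lifts of any three noncollinear points in it. It follows that $t_0,\dots,t_3$ are algebraic over the lifts of any four affinely independent points. So those four lifts are algebraically independent.

Finally, choose one point other than $u_0$ on each line of $\Pi$ through $u_0$. Their lifts are indexed by $\bP^2(\bF_\ell)$, and they satisfy the hypotheses of Theorem \ref{t:matroid} over $F=k(t_0)$. Thus $\ell=p$. This contradiction completes Step 3 and the proof of Theorem \ref{t:main}.

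\begin{thebibliography}{EHK}

\bibitem[Ab]{Ab} S. S. Abhyankar, \emph{Galois theory on the line in nonzero characteristic}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[AV]{AV} F. Amoroso and E. Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. 150 (2009).

\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, Cambridge University Press, 1993.

\bibitem[Bu]{Bu} T. Burness, \emph{Simple groups, fixed point ratios and applications}, arXiv:1707.03564.

\bibitem[CT]{CT} A. Cadoret and A. Tamagawa, \emph{Gonality of abstract modular curves in positive characteristic}, Compos. Math. 152 (2016).

\bibitem[Ch]{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem[CP]{CP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. 8 (1999).

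\bibitem[EHK]{EHK} J. Ellenberg, C. Hall and E. Kowalski, \emph{Expander graphs, gonality, and variation of Galois representations}, Duke Math. J. 161 (2012).

\bibitem[EH]{EH} D. Evans and E. Hrushovski, \emph{Projective planes in algebraically closed fields}, Proc. London Math. Soc. 62 (1991).

\bibitem[FM]{FM} D. Frohardt and K. Magaard, \emph{Composition factors of monodromy groups}, Ann. of Math. 154 (2001).

\bibitem[Go]{Go} G. Gordon, \emph{Algebraic characteristic sets of matroids}, J. Combin. Theory Ser. B 44 (1988).

\bibitem[Gow]{Gow} W. T. Gowers, \emph{Quasirandom groups}, Combin. Probab. Comput. 17 (2008).

\bibitem[Gu]{Gu} R. Guralnick, \emph{Monodromy groups of coverings of curves}, in Galois groups and fundamental groups, MSRI Publ. 41, 2003.

\bibitem[GT]{GT} R. Guralnick and J. Thompson, \emph{Finite groups of genus zero}, J. Algebra 131 (1990).

\bibitem[KN]{KN} B. Kadets and D. Neftin, \emph{Hilbert irreducibility for algebraic points}, arXiv:2606.10584.

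\bibitem[KL]{KL} P. Kleidman and M. Liebeck, \emph{The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.

\bibitem[LS]{LS} M. Liebeck and A. Shalev, \emph{Simple groups, permutation groups, and probability}, J. Amer. Math. Soc. 12 (1999).

\bibitem[Lu]{Lu} F. L\"ubeck, \emph{Small degree representations of finite Chevalley groups in defining characteristic}, LMS J. Comput. Math. 4 (2001).

\bibitem[NZ]{NZ} D. Neftin and M. Zieve, \emph{Monodromy groups of indecomposable coverings of bounded genus}, arXiv:2403.17167.

\bibitem[Po]{Po} B. Poonen, \emph{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. 14 (2007).

\bibitem[Ra]{Ra} M. Raynaud, \emph{Caract\'eristique d'Euler--Poincar\'e d'un faisceau et cohomologie des vari\'et\'es ab\'eliennes}, S\'eminaire Bourbaki, Exp. 286 (1965).

\bibitem[Sc]{Sc} L. Scott, \emph{Matrices and cohomology}, Ann. of Math. 105 (1977).

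\end{thebibliography}

\end{document}
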